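\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\dist}{\operatorname{dist}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\cA{{\mathcal A}}
\def\cD{{\mathcal D}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cS{{\mathcal S}}
\def\cU{{\mathcal U}}

\title[Singular flows away from tangencies]{Entropy expansiveness for singular flows away from homoclinic tangencies}
\author{Claude}
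\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every $C^1$ vector field away from homoclinic tangencies is asymptotically entropy expansive, in any dimension and whatever its singularities are. If the singular set is totally disconnected, for instance finite, then the vector field is robustly entropy expansive. It follows that, away from tangencies, the metric entropy is upper semi-continuous and measures of maximal entropy exist. Moreover, the topological entropy is continuous at every star flow, and at every three-dimensional flow away from tangencies.
\end{abstract}

\maketitle

\section{Introduction}

One of the basic tools for finding measures of maximal entropy is the notion of entropy expansiveness, due to Bowen~\cite{B72}, together with its asymptotic version, due to Misiurewicz~\cite{M76}. Both say that a system cannot hide entropy at small scales. Let $X$ be a $C^1$ vector field on a closed manifold $M$, with flow $\phi_t$.

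\begin{definition}
For $\varepsilon>0$, put
$$
B_\infty(x,\varepsilon)=\{y: d(\phi_t(x),\phi_t(y))\le\varepsilon \mbox{ for all } t\in\RR\}.
$$
The {\em tail entropy} at scale $\varepsilon$ is $h^*(X,\varepsilon)=\sup_{x} h_{top}(\phi_1,B_\infty(x,\varepsilon))$. The vector field is {\em entropy expansive} if $h^*(X,\varepsilon)=0$ for some $\varepsilon>0$. It is {\em asymptotically entropy expansive} if $h^*(X,\varepsilon)\to0$ as $\varepsilon\to0$.
\end{definition}

All $C^\infty$ systems are asymptotically entropy expansive~\cite{Buzzi}. In finite regularity this is false, and measures of maximal entropy need not exist~\cite{M73,DN}. The usual counterexamples contain small horseshoes created from a {\em homoclinic tangency}, that is, a non-transverse intersection between the stable and unstable manifolds of a hyperbolic periodic orbit. A system is {\em away from tangencies} if it is not a $C^1$ limit of systems with such an intersection. Liao, Viana and Yang~\cite{LVY} proved that every diffeomorphism away from tangencies is entropy expansive; see also~\cite{DFPV}.

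Their proof uses fake foliations of uniform size, tangent to a dominated splitting. For a flow, the splitting lives on the normal bundle of the regular orbits, and it controls nearby orbits only up to a distance proportional to the flow speed. Near a singularity this distance is much smaller than $\varepsilon$, and the following problem has remained open.

\begin{problem}\label{q.1}
Are singular flows away from tangencies entropy expansive, say when the singularities are hyperbolic? Is their metric entropy upper semi-continuous, and do they have measures of maximal entropy?
\end{problem}

The closest earlier work is that of Shi, Yang and Yang~\cite{SYY}. For flows away from tangencies with hyperbolic singularities, they bound the defect of upper semi-continuity at a measure $\mu$ by a constant times $\mu(\Sing(X))$. This gives semi-continuity at the measures that do not charge the singularities.

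The other answers need some form of hyperbolicity. Pacifico, Yang and Yang obtained entropy expansiveness for sectional hyperbolic sets~\cite{PYY21}. They later obtained almost expansiveness for the multi-singular hyperbolic sets of~\cite{BD,CDYZ}, hence for an open and dense set of star flows~\cite{PYY25}. (A flow is {\em star} if, robustly, all its periodic orbits and singularities are hyperbolic.) Komuro expansivity of multi-singular hyperbolic sets is the subject of the recent paper~\cite{PYYZ}.

In this paper we answer Problem~\ref{q.1}.

\begin{main}\label{m.A}
Let $X$ be a $C^1$ vector field away from tangencies. Then there are a $C^1$ neighborhood $\cU$ of $X$ and constants $c,\varepsilon_0>0$ such that, for every $Y\in\cU$ and $0<\varepsilon\le\varepsilon_0$:
\begin{enumerate}
\item $h^*(Y,\varepsilon)\le c\,\varepsilon|\log\varepsilon|$;
\item if $\Sing(X)$ is totally disconnected, then $h^*(Y,\varepsilon)=0$.
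\end{enumerate}
\end{main}

No genericity is assumed. The second item covers all vector fields with finitely many singularities, hyperbolic or not, and in particular all star flows. The first item has no hypothesis on the singularities, and it is enough for the following consequences.

\begin{maincor}\label{mc.B}
Let $X$ be a $C^1$ vector field away from tangencies.
\begin{enumerate}
\item If $X_n\to X$ in the $C^1$ topology and $\mu_n\to\mu$, with $\mu_n$ invariant for $X_n$, then $\limsup h_{\mu_n}(X_n)\le h_\mu(X)$.
\item Every continuous potential has an equilibrium state. In particular, $X$ has a measure of maximal entropy.
\item The topological entropy is upper semi-continuous at $X$.
\item The time-one map has a principal symbolic extension.
\end{enumerate}
\end{maincor}

\begin{maincor}\label{mc.C}
The topological entropy is continuous, for the $C^1$ topology, at every star vector field. If $\dim M=3$, it is continuous at every vector field away from tangencies.
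\end{maincor}

Our starting point is the treatment of singularities in the entropy dichotomy of Pacifico, Yang and Yang~\cite[Section 3]{PYY}. There, a passage near a singularity is described by the cones of the linear part. The flow direction turns from one cone to the next in bounded time, and objects whose size is proportional to the flow speed need to be compared only at well-chosen moments of the passage. We apply this idea to the vector joining two orbits. If the orbits are close relative to the flow speed at the two ends of a passage, then the unstable cone of the normal bundle is preserved across it. In between, their distance may be much larger than the flow speed.

This gives no rate of expansion, and none is needed. After conditioning on a relative Pinsker factor, ergodicity forces almost all nearby pairs in a Bowen ball to lie in the same cone. Ruelle's argument, applied forward or backward in time, then shows that the Bowen ball carries no entropy.

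When $\Sing(X)$ contains a non-trivial continuum, we do not obtain the exact vanishing of the tail entropy. We expect that it still holds.

\begin{conjecture}
The second item of Theorem~\ref{m.A} is true without the assumption on $\Sing(X)$.
\end{conjecture}

\subsubsection*{Organization of the paper}
Section~\ref{s.2} gathers the known results that we use on domination and on conditional entropy. Section~\ref{s.3} studies pairs of orbits near singularities and proves the invariance of the cone. Theorem~\ref{m.A} and its corollaries are proved in Section~\ref{s.4}.

\section{Preliminaries}\label{s.2}

From now on $M$ is a closed Riemannian manifold of dimension $d$, and $X$ is away from tangencies. For a vector field $Y$ close to $X$ we write $\phi_t$ for its flow, $\Phi_t=D\phi_t$ for the tangent flow, and $x_t=\phi_t(x)$. Constants implicit in $O(\cdot)$ are uniform for $Y$ in a neighborhood of $X$.

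\subsection{The linear Poincar\'e flow and domination}

At a regular point $x$, let $N_x$ be the orthogonal complement of $Y(x)$, and let $\pi:T_xM\to N_x$ be the orthogonal projection. We identify $N_x$ with $T_xM/\RR Y(x)$. The {\em linear Poincar\'e flow} is $\psi_t=\pi\circ\Phi_t|_N$. It satisfies $\|\psi_t\|\le\|\Phi_t\|$. For an ergodic measure that does not charge $\Sing(Y)$, the flow direction has exponent zero, and the remaining Lyapunov exponents of $\Phi_t$ are those of $\psi_t$.

\begin{definition}
Let $1\le i\le d-2$. A regular orbit is {\em $(C,\lambda)$-dominated of index $i$} if it carries a $\psi_t$-invariant splitting $N=E\oplus F$ with $\dim E=i$ such that, at each of its points,
$$
\|\psi_t|_{E_x}\|\cdot\|\psi_{-t}|_{F_{x_t}}\|\le Ce^{-\lambda t}\quad\mbox{for all } t\ge0.
$$
We write $w=w^E+w^F$ for the decomposition of $w\in N_x$.
\end{definition}

We will use the standard properties of domination for bounded cocycles. The splitting of a given index is unique, whatever the constants. The angle between $E$ and $F$ is bounded below. Domination with fixed constants passes to limits of cocycles, and the splittings converge.

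The next result is due to Wen~\cite{W02,W04}. For the version for flows, see~\cite[Section 2]{GY}.

\begin{lemma}\label{l.wen}
There are an open neighborhood $\cU_0$ of $X$ and constants $C,\lambda,T>0$ with the following property. Every periodic orbit of $Y\in\cU_0$ of period $\Pi>T$ has an invariant splitting $N=N^s\oplus N^c\oplus N^u$, where $\dim N^c\le1$ and some bundles may be trivial, such that:
\begin{itemize}
\item the splittings $N^s\oplus(N^c\oplus N^u)$ and $(N^s\oplus N^c)\oplus N^u$ are $(C,\lambda)$-dominated;
\item for every $x$ on the orbit, $\prod_{k=0}^{[\Pi/T]-1}\|\psi_T|_{N^s(x_{kT})}\|\le Ce^{-\lambda\Pi}$, and the same holds for $N^u$ under $-Y$.
\end{itemize}
\end{lemma}

The constants $C,\lambda$ are now fixed, and ``dominated'' will mean $(C,\lambda)$-dominated. The passage from periodic orbits to measures is well known (compare~\cite{LVY,SYY}); we include the argument.

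\begin{proposition}\label{p.dom}
Let $Y\in\cU_0$, and let $\mu$ be an ergodic measure of $Y$ with positive entropy. Then there is $i$ such that $\mu$-almost every orbit is dominated of index $i$, with non-positive exponents along $E$ and non-negative exponents along $F$.
\end{proposition}

\begin{proof}
By the ergodic closing lemma for flows~\cite{W96}, $\mu$ is the limit of measures $\mu_n$ carried by periodic orbits of vector fields $Y_n\to Y$. The periods tend to infinity, since $\mu$ is carried neither by a periodic orbit nor by a singularity. We may assume that the dimensions in Lemma~\ref{l.wen} do not depend on $n$. Then the splittings converge to a dominated splitting $N^s\oplus N^c\oplus N^u$ over the regular points of the support of $\mu$.

The functions $\log\|\psi_T|_{N^s}\|$ are uniformly bounded and $\mu(\Sing(Y))=0$, so their integrals converge. Averaging the second item of Lemma~\ref{l.wen} along the periodic orbits gives
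$$
\int\log\|\psi_T|_{N^s}\|\,d\mu\le-\lambda T.
$$
Hence the exponents along $N^s$ are negative. Likewise, those along $N^u$ are positive. We attach $N^c$ to $N^s$ if its exponent is non-positive, and to $N^u$ otherwise. This defines $E$ and $F$. Both are non-trivial, by Ruelle's inequality~\cite{R} for $Y$ and $-Y$.
\end{proof}

\subsection{Conditional entropy}

Let $G$ be an invertible measure-preserving map of a standard probability space $(\Omega,\nu)$, with finite entropy. For an invariant $\sigma$-algebra $\cA$, we write $h_\nu(G|\cA)$ for the entropy of $G$ minus that of the factor $\cA$. Equivalently, it is the supremum of the conditional entropies $h_\nu(G,\xi|\cA)$ over finite partitions $\xi$. If $\nu_\omega$ are the conditional measures with respect to $\cA$, we put
$$
\nu\times_\cA\nu=\int\nu_\omega\times\nu_\omega\,d\nu(\omega).
$$

We need two classical facts. The first is the conditional variational principle~\cite{LW,DS}.

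\begin{lemma}\label{l.var}
Let $G$ be a homeomorphism of a compact metric space $\Omega$ with finite topological entropy, and let $q:\Omega\to Z$ be a topological factor map. Let $\cA$ be the preimage of the Borel $\sigma$-algebra of $Z$. Then
$$
\sup_{z\in Z}h_{top}(G,q^{-1}(z))=\sup_{\nu\ \mathrm{ergodic}}h_\nu(G|\cA).
$$
\end{lemma}

\begin{lemma}\label{l.pinsker}
If $\nu$ is ergodic and $\cA$ is invariant, there is an invariant $\sigma$-algebra $\cP\supset\cA$ such that $h_\nu(G|\cP)=h_\nu(G|\cA)$ and $\nu\times_\cP\nu$ is ergodic for $G\times G$.
\end{lemma}

Here $\cP$ is the relative Pinsker algebra, the largest factor with zero entropy over $\cA$. Isometric extensions add no entropy, so $\cP$ has no non-trivial isometric extension inside $\Omega$. By the Furstenberg--Zimmer dichotomy, $\nu\times_\cP\nu$ is ergodic. See~\cite{Gl}.

\section{Pairs of flow orbits near singularities}\label{s.3}

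The goal of this section is Proposition~\ref{p.cone}, which carries a cone condition across a passage near the singular set. We first define the relative position of two orbits, and then describe domination for linear vector fields.

\subsection{The relative position of two orbits}

In a chart one has $Y(y_\theta)=Y(y)+O(|\theta|\,|Y(y)|)$ for small $\theta$, and $Y(y)=Y(x)+O(|y-x|)$. Integrating, we get
\begin{equation}\label{e.slide}
y_\theta-x=(y-x)+\theta Y(x)+O\big(|\theta|\,|y-x|+\theta^2|Y(x)|\big).
\end{equation}
Note that $|y-x|$ is allowed to be larger than $|Y(x)|$ in this formula.

For a regular point $x$, define the {\em relative distance}
$$
d^*(x,y)=\frac{d(x,y)}{|Y(x)|}.
$$
Take $\theta_0>0$ small, and then $\beta_0>0$ small. If $d^*(x,y)\le\beta_0$, the function $\theta\mapsto\langle\exp_x^{-1}(y_\theta),Y(x)\rangle$ has derivative at least $|Y(x)|^2/2$ on $[-\theta_0,\theta_0]$. It has a unique zero $\theta$ in this interval, and $\theta=O(d^*(x,y))$. We put
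$$
w(x,y)=\exp_x^{-1}(y_\theta)\in N_x.
$$
This vector does not change when $y$ is moved along its orbit for a short time. By~\eqref{e.slide},
\begin{equation}\label{e.w}
w(x,y)=\pi(v)+O\big(d^*(x,y)\,|v|\big),\qquad\mbox{where } v=\exp_x^{-1}(y).
\end{equation}
The same formula holds with $v=y-x$ in a fixed smooth chart.

\begin{lemma}\label{l.bounded}
Consider sequences of vector fields $Y\to X$, of points $x,y$ with $d^*(x,y)\to0$, and of bounded times $t\in\RR$. Then $d^*(x_t,y_t)\to0$ and
$$
w(x_t,y_t)=\psi_t(w(x,y))+o(|w(x,y)|).
$$
\end{lemma}

\begin{proof}
Over a bounded time, distances and flow speeds change by bounded factors. This gives the first claim. For the second, slide $y$ along its orbit so that $y=\exp_x(w)$, with $w=w(x,y)$. The flows converge in the $C^1$ topology, so their derivatives are equicontinuous. Hence $\exp_{x_t}^{-1}(y_t)=\Phi_t(w)+o(|w|)$, and we conclude by~\eqref{e.w}.
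\end{proof}

\begin{definition}
Assume that the orbit of $x$ is dominated of index $i$ and that $d^*(x,y)\le\beta_0$. The pair $(x,y)$ is in {\em unstable position} if $|w(x,y)^E|<|w(x,y)^F|$.
\end{definition}

\subsection{Domination for linear vector fields}

Let $A$ be any real $d\times d$ matrix, and let $a_1\le\cdots\le a_d$ be the real parts of its eigenvalues. A {\em block} is the sum of the generalized eigenspaces whose eigenvalues have a given real part. Fix $1\le i\le d-2$ and write
$$
\RR^d=V^-\oplus V^0\oplus V^+.
$$
Here $V^0$ is the block of $a_{i+1}$, and $V^-$, $V^+$ are the sums of the lower and of the higher blocks. We will refer to the two gap conditions
$$
(\mathrm G^-):\ a_i<a_{i+1},\qquad\qquad(\mathrm G^+):\ a_{i+1}<a_{i+2}.
$$
The first says that $\dim V^-=i$, and the second that $\dim(V^-\oplus V^0)=i+1$.

For a line $\ell$, the map $e^{tA}$ induces a map $\RR^d/\ell\to\RR^d/e^{tA}\ell$. This is the extended linear Poincar\'e flow of Li, Gan and Wen~\cite{LGW}. Let $\cD$ be the set of lines along whose orbit it is dominated of index $i$. The set $\cD$ is compact and invariant, and the splitting $E(\ell)\oplus F(\ell)$ is continuous on it. The last item below is a version of an argument from~\cite{LGW}; see also~\cite[Section 2]{CDYZ}.

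\begin{lemma}\label{l.linear}
Let $\ell\in\cD$ be contained in a block.
\begin{enumerate}
\item If $\ell\subset V^-$, then $(\mathrm G^+)$ holds. If $\ell\subset V^+$, then $(\mathrm G^-)$ holds. If $\ell\subset V^0$, then at least one of them holds.
\item If $(\mathrm G^+)$ holds and $\ell\subset V^-\oplus V^0$, then $F(\ell)$ is the image of $V^+$ in $\RR^d/\ell$. If $(\mathrm G^-)$ holds and $\ell\subset V^0\oplus V^+$, then $E(\ell)$ is the image of $V^-$.
\end{enumerate}
Furthermore:
\begin{enumerate}
\item[(3)] If both gap conditions hold, then $\cD$ contains no line $\RR(\xi^-+\xi^+)$ with $\xi^\pm\in V^\pm\setminus\{0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Along the orbit of $\ell$, the quotient is the direct sum of the images of the blocks. On each of them the growth is that of the block, up to polynomial factors. So the exponents of the quotient are $a_1,\dots,a_d$, with one copy of the exponent of $\ell$ removed. By domination, the $i$-th term of this list is smaller than the next one. In the three cases of (1), these two terms are respectively $(a_{i+1},a_{i+2})$, $(a_i,a_{i+1})$ and $(a_i,a_{i+2})$. This proves (1). Item (2) follows from the uniqueness of the dominated splitting of index $i$.

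For (3), suppose that $\ell'=\RR(\xi^-+\xi^+)$ belongs to $\cD$. As $t\to+\infty$, the line $e^{tA}\ell'$ accumulates only on lines of $\cD$ lying in a block of $V^+$. By (2) and continuity, the angle between the image of $V^-$ and $E(e^{tA}\ell')$ tends to zero. On the other hand, the forward iterates of a vector outside $E(\ell')$ approach $F$ in direction. Hence the image of $V^-$ lies in $E(\ell')$. Reversing time, the image of $V^+$ lies in $F(\ell')$. But $\xi^-$ and $-\xi^+$ have the same non-zero image in $\RR^d/\ell'$, a contradiction.
\end{proof}

For a suitable norm, all thin cones around $V^+$, or around $V^0\oplus V^+$, are strictly forward invariant under $\dot u=Au$. Each of them remains invariant under small time-dependent perturbations of $A$. We record this in the following form.

\begin{lemma}\label{l.cones}
Let $u_n$ be non-zero solutions of $\dot u=A_n(t)u$ on compact intervals $I_n$, where $\sup_{I_n}\|A_n(t)-A\|\to0$. Let $W$ be $V^+$ or $V^0\oplus V^+$. If $\angle(u_n,W)\to0$ at the left end of $I_n$, then $\angle(u_n,W)\to0$ uniformly on $I_n$. The same holds for $W=V^-$ and the right end.
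\end{lemma}

\subsection{Invariance of the cone across a passage}

Fix an integer $m\ge1$ with $Ce^{-\lambda m}\le1/2$.

\begin{proposition}\label{p.cone}
There are a neighborhood $\cU\subset\cU_0$ of $X$ and constants $\delta>0$, $\beta\in(0,\beta_0)$ with the following property. Let $Y\in\cU$, let the orbit of $x$ be dominated of index $i$, and let $y\in M$ and $\tau\ge m$ be such that:
\begin{enumerate}
\item $d^*(x,y)\le\beta$ and $d^*(x_\tau,y_\tau)\le\beta$;
\item either $\tau=m$, or the segments $\phi_{[0,\tau]}(x)$ and $\phi_{[0,\tau]}(y)$ lie in a common ball of radius $\delta$.
\end{enumerate}
If $(x,y)$ is in unstable position, then so is $(x_\tau,y_\tau)$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence of counterexamples, with a fixed index $i$, along which $Y\to X$, $\delta\to0$ and $\beta\to0$. We omit the index of the sequence and pass to subsequences freely. Write $w(t)=w(x_t,y_t)$ whenever it is defined. By assumption,
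$$
|w(0)^E|<|w(0)^F|\qquad\mbox{and}\qquad|w(\tau)^F|\le|w(\tau)^E|.
$$
If $\tau$ stays bounded, this contradicts Lemma~\ref{l.bounded} and the choice of $m$. So $\tau\to\infty$. Observe that $w(\tau)\ne0$: otherwise $y_\theta=x$ for some small $\theta$, and then $w(0)=0$.

The balls in (2) shrink to a point $z$. We work in the exponential chart at $z$ and put $A=DX(z)$. The vector $Y(x_t)$ solves $\dot u=DY(x_t)u$. For a fixed time shift $\theta$, the vector $v(t)=y_{t+\theta}-x_t$ solves
$$
\dot v=\Big(\int_0^1DY(x_t+\sigma v(t))\,d\sigma\Big)v.
$$
Both matrices converge uniformly to $A$ as long as $t$ and $t+\theta$ belong to $[0,\tau]$. Thus Lemma~\ref{l.cones} applies to both vectors. Moreover, since domination passes to limits:
\begin{itemize}
\item[$(*)$] if $t\to\infty$ and $\tau-t\to\infty$, then every limit $\ell$ of the lines $\RR Y(x_t)$ belongs to $\cD$, and the splittings at $x_t$ converge to $E(\ell)\oplus F(\ell)$.
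\end{itemize}

\noindent{\em Step 1. We wait until the flow direction has finished turning.}
Let $\ell_0$ and $\ell_1$ be the limits of $\RR Y(x)$ and $\RR Y(x_\tau)$. For each fixed $t>0$, the flow directions at times $t$ and $\tau-t$ converge to $e^{tA}\ell_0$ and $e^{-tA}\ell_1$. When $t$ is large, each of these two lines is close to a single block. By Lemma~\ref{l.bounded}, the relative distances at times $t$ and $\tau-t$ tend to zero, and
$$
\limsup\frac{|w(t)^E|}{|w(t)^F|}\le Ce^{-\lambda t},\qquad
\limsup\frac{|w(\tau-t)^F|}{|w(\tau-t)^E|}\le Ce^{-\lambda t}.
$$
Let $t^-\le\tau/3$ tend to infinity slowly enough, and put $t^+=\tau-t^-$. Using $(*)$, we obtain:
\begin{itemize}
\item $d^*(x_{t^\pm},y_{t^\pm})\to0$;
\item the lines $\RR Y(x_{t^\pm})$ converge to lines $\ell^\pm\in\cD$, each contained in a block;
\item $\angle(w(t^-),F(\ell^-))\to0$ and $\angle(w(t^+),E(\ell^+))\to0$.
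\end{itemize}

\noindent{\em Step 2. We choose the time shifts.}
Suppose that $(\mathrm G^+)$ holds and $\ell^-\subset V^-\oplus V^0$. By Lemma~\ref{l.linear}(2), the unit vectors $w(t^-)/|w(t^-)|$ converge to the projection of a non-zero vector of $V^+$. Slide $y_{t^-}$ to the normal section at $x_{t^-}$. By~\eqref{e.slide}, a further slide of time $O(|w(t^-)|/|Y(x_{t^-})|)$ adds the missing component along the flow, with an error $o(|w(t^-)|)$. So there are shifts $\theta^-\to0$ such that the non-zero vector $v^{\rm in}(t)=y_{t+\theta^-}-x_t$ approaches $V^+$ in direction at $t=t^-$. By Lemma~\ref{l.cones},
\begin{equation}\label{e.in}
\angle(v^{\rm in}(t),V^+)\to0\quad\mbox{uniformly on }[t^-,t^+].
\end{equation}

Symmetrically, suppose that $(\mathrm G^-)$ holds and $\ell^+\subset V^0\oplus V^+$. Then there are shifts $\theta^+\to0$ such that the non-zero vector $v^{\rm out}(t)=y_{t+\theta^+}-x_t$ satisfies
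\begin{equation}\label{e.out}
\angle(v^{\rm out}(t),V^-)\to0\quad\mbox{uniformly on }[t^-,t^+].
\end{equation}

\noindent{\em Step 3. We reach a contradiction.}
We claim that one of the following cases occurs:
\begin{enumerate}
\item[(a)] $(\mathrm G^+)$ holds and both lines $\ell^\pm$ lie in $V^-\oplus V^0$;
\item[(b)] $(\mathrm G^-)$ holds and both lines $\ell^\pm$ lie in $V^0\oplus V^+$;
\item[(c)] both gap conditions hold, $\ell^-\subset V^-$ and $\ell^+\subset V^+$.
\end{enumerate}
Indeed, by Lemma~\ref{l.cones} applied to $Y(x_t)$, the space containing $\ell^+$ does not come before the one containing $\ell^-$ in the list $V^-,V^0,V^+$. The claim then follows from Lemma~\ref{l.linear}(1).

In case (a) we have~\eqref{e.in}. Since $\theta^-\to0$, we also have $|v^{\rm in}(t^+)|=o(|Y(x_{t^+})|)$. The space $V^+$ is transverse to $\ell^+$, so~\eqref{e.w} shows that $w(t^+)$ approaches the image of $V^+$ in direction. This image is $F(\ell^+)$ by Lemma~\ref{l.linear}(2), contradicting Step 1. Case (b) is the same with time reversed.

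In case (c) we have both~\eqref{e.in} and~\eqref{e.out}. Put $\theta=\theta^+-\theta^-$, which tends to zero. Applying~\eqref{e.slide} to $x_t$ and $y_{t+\theta^-}$, we get
$$
v^{\rm out}(t)-v^{\rm in}(t)+o(|v^{\rm in}(t)|)=\theta\,\big(Y(x_t)+o(|Y(x_t)|)\big),
$$
uniformly on $[t^-,t^+]$. Since $V^-\cap V^+=\{0\}$, the norm of the left-hand side is comparable to $|v^{\rm in}(t)|+|v^{\rm out}(t)|>0$, and its direction approaches $V^-\oplus V^+$. Therefore
$$
\angle(Y(x_t),V^-\oplus V^+)\to0\quad\mbox{uniformly on }[t^-,t^+].
$$
The flow direction moves continuously from near $V^-$ to near $V^+$. So at some time in $[t^-,t^+]$ its components in $V^-$ and $V^+$ have equal norms. By $(*)$, a limit of the flow directions at these times belongs to $\cD$. This contradicts Lemma~\ref{l.linear}(3).
\end{proof}

\section{Proof of Theorem~\ref{m.A}}\label{s.4}

Let $\cU,\delta,\beta$ be given by Proposition~\ref{p.cone}. Fix $Y\in\cU$ and $\varepsilon<\delta/4$, and write $g=\phi_m$. The compact set
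$$
\Omega=\{(z,x)\in M\times M: x\in B_\infty(z,\varepsilon)\}
$$
is invariant under $G=g\times g$. Let $\cA$ be the $\sigma$-algebra generated by the first coordinate. By Lemma~\ref{l.var},
\begin{equation}\label{e.tail}
m\,h^*(Y,\varepsilon)=\sup_{\nu\ \mathrm{ergodic}}h_\nu(G|\cA).
\end{equation}
We fix an ergodic measure $\nu$ on $\Omega$, and denote by $\mu$ its second marginal. The proof has two parts:
\begin{enumerate}
\item $h_\nu(G|\cA)$ is bounded by the entropy of any partition that makes Proposition~\ref{p.cone} applicable along entire orbits;
\item such a partition can be chosen with entropy $O(\varepsilon|\log\varepsilon|)$, and can be chosen trivial when $\Sing(X)$ is totally disconnected.
\end{enumerate}

\subsection{Cone invariance implies zero conditional entropy}

\begin{definition}
Let $x$ be a regular point. An integer $k$ is a {\em close time} for $(x,y)$ if $d^*(g^kx,g^ky)\le\beta$. The pair is {\em controlled} if, for any two consecutive close times $k<k'$ with $k'>k+1$, the segments $\phi_{[km,k'm]}(x)$ and $\phi_{[km,k'm]}(y)$ lie in a common ball of radius $\delta$.

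A countable Borel partition $\cQ$ of $M$ is {\em controlling} if $(x,y)$ is controlled whenever $x$ is regular, $y\in B_\infty(x,2\varepsilon)$, and $g^kx$, $g^ky$ lie in the same element of $\cQ$ for every $k\in\ZZ$.
\end{definition}

\begin{proposition}\label{p.zero}
If $\cQ$ is controlling, then $h_\nu(G|\cA)\le H_\mu(\cQ)$.
\end{proposition}

\begin{proof}
Since $h_\nu(G|\cA)\le h_\mu(g)$, we may assume that $h_\mu(g)>0$. The average $\frac1m\int_0^m(\phi_t)_*\mu\,dt$ is then an ergodic measure of the flow with positive entropy. The conclusion of Proposition~\ref{p.dom} concerns entire orbits, so it holds for $\mu$-almost every point. We use the splitting $E\oplus F$ that it provides.

We regard partitions of $M$ as partitions of $\Omega$, through the second coordinate. Let $\cA'=\cA\vee\bigvee_{k\in\ZZ}G^{-k}\cQ$, and let $\cP\supset\cA'$ be given by Lemma~\ref{l.pinsker}. Then
$$
h_\nu(G|\cA)\le H_\mu(\cQ)+h_\nu(G|\cA')=H_\mu(\cQ)+h_\nu(G|\cP).
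$$
It remains to prove that $h_\nu(G|\cP)=0$.

\smallskip
\noindent{\em Step 1. Almost all close pairs are in the same position.}
Let $\hat\nu=\nu\times_\cP\nu$. For $(\omega,\omega')\in\Omega\times\Omega$, denote by $x$ and $y$ the second coordinates of $\omega$ and $\omega'$. Since $\cP\supset\cA'$, the points $\omega$ and $\omega'$ have $\hat\nu$-almost surely the same first coordinate and the same $\cQ$-itinerary. Hence $(x,y)$ is almost surely controlled.

Let $\cS$ be the set of pairs with $d^*(x,y)\le\beta$. For almost every $\omega$, the point $x$ is regular and $\omega$ lies in the support of its conditional measure $\nu_\omega$. So $\hat\nu(\cS)>0$. By Proposition~\ref{p.cone}, the set of pairs of $\cS$ in unstable position is forward invariant under the first return map of $G\times G$ to $\cS$. This map is ergodic, so the set has either zero or full measure in $\cS$.

In the first case, $|w(x,y)^F|\le|w(x,y)^E|$ almost everywhere on $\cS$. In the second case the opposite inequality holds. Replacing $G$ by $G^{-1}$ exchanges the roles of $E$ and $F$ and does not change the conditional entropy. So it is enough to treat the first inequality. Consider the closed cone
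$$
K_x=\{v\in T_xM:|\pi(v)^F|\le|\pi(v)^E|\}.
$$
By~\eqref{e.w}, for almost every pair in $\cS$,
\begin{equation}\label{e.tangent}
\dist(\exp_x^{-1}(y),K_x)=O\big(d(x,y)^2/|Y(x)|\big).
\end{equation}

\noindent{\em Step 2. Close pairs do not separate exponentially.}
Write $T_xM=V_x\oplus U_x$, where $V_x$ and $U_x$ are the sums of the Oseledets spaces of $g$ with non-positive and with positive exponents. A non-zero vector $u\in U_x$ is not parallel to $Y(x)$, and $\pi(u)$ is exponentially contracted in the past. The exponents along $E$ are non-positive, so $\pi(u)\in F_x$. Thus $U_x\cap K_x=\{0\}$.

Given $\gamma>0$, we can therefore find $D>1$ and a set $\Gamma$ with $\mu(\Gamma)>1-\gamma$ such that, for $x\in\Gamma$:
\begin{itemize}
\item $|Y(x)|\ge1/D$, and the projections of the splitting $V_x\oplus U_x$ have norm at most $D$;
\item $\|Dg^n|_{V_x}\|\le De^{\gamma n}$ for every $n\ge0$;
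\item $|u|\le D\dist(u,K_x)$ for every $u\in U_x$.
\end{itemize}
Fix $n\ge1$ and let $r\to0$. Take a $\hat\nu$-typical pair with $x\in\Gamma\cap g^{-n}\Gamma$ and $d(x,y)\le r$, and decompose $\exp_x^{-1}(y)=v+u$ along $V_x\oplus U_x$. Then
$$
\exp_{g^nx}^{-1}(g^ny)=Dg^n(v)+Dg^n(u)+o(r),\qquad|Dg^n(v)|\le D^2e^{\gamma n}r.
$$
For small $r$, the $n$-th iterate of the pair belongs to $\cS$. By~\eqref{e.tangent}, the vector on the left is within $o(r)$ of $K_{g^nx}$. Since $g^nx\in\Gamma$, we get $|Dg^n(u)|\le D^3e^{\gamma n}r+o(r)$. All the errors are uniform. Hence, for $r$ small enough,
\begin{equation}\label{e.slow}
d(g^nx,g^ny)\le3D^3e^{\gamma n}r.
\end{equation}

\noindent{\em Step 3. Ruelle's counting argument.}
As in~\cite{R}, take finite partitions $\xi_r$ of $M$ with diameter at most $r$, such that every ball of radius $Rr$ with $R\ge1$ meets at most $c_0R^d$ elements. The constant $c_0$ depends only on $M$. Since $\cP$ determines the first coordinate,
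$$
n\,h_\nu(G|\cP)=\lim_{r\to0}h_\nu(G^n,\xi_r|\cP)\le\liminf_{r\to0}H_\nu(G^{-n}\xi_r\,|\,\xi_r\vee\cP).
$$

Call an atom of $\xi_r\vee\cP$ good if its conditional measure charges the set where $x\in\Gamma\cap g^{-n}\Gamma$. By~\eqref{e.slow} and Fubini's theorem, almost every good atom is covered, up to a null set, by $c_0(3D^3e^{\gamma n})^d$ elements of $G^{-n}\xi_r$. The other atoms have total measure at most $2\gamma$. Each of them meets at most $c_0L^{nd}$ elements, where $L\ge1$ is a Lipschitz constant of $g$. Consequently,
$$
n\,h_\nu(G|\cP)\le\log c_0+d\log(3D^3)+\gamma nd+2\gamma nd\log L.
$$
We divide by $n$, let $n\to\infty$, and then let $\gamma\to0$. This gives $h_\nu(G|\cP)=0$.
\end{proof}

\subsection{Construction of controlling partitions}

Let $\kappa$ be such that, for every $Y\in\cU$, the segment $\phi_{[-m,m]}(x)$ has length at most $\kappa|Y(x)|$. We begin with the easier case.

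\begin{lemma}\label{l.trivial}
Assume that $\Sing(X)$ is totally disconnected. If $\cU$ and $\varepsilon$ are small enough, then the trivial partition is controlling.
\end{lemma}

\begin{proof}
The compact set $\Sing(X)$ is covered by finitely many pairwise disjoint open sets of diameter less than $\delta/2$. Let $W$ be their union. After shrinking $\cU$, there is $s>0$ such that $|Y(x)|<s$ implies $\phi_{[-m,m]}(x)\subset W$, for all $Y\in\cU$. Take $\varepsilon\le\beta s/2$.

Let $y\in B_\infty(x,2\varepsilon)$, and let $k<k'$ be consecutive close times with $k'>k+1$. For $k<j<k'$ we have $|Y(g^jx)|<s$, because $j$ is not a close time. So $\phi_{[km,k'm]}(x)$ lies in $W$. Being connected, it has diameter less than $\delta/2$. The segment of $y$ stays within $2\varepsilon<\delta/2$ of it, so the pair is controlled.
\end{proof}

In general, an orbit may drift along the singular set and leave every small ball while its speed stays small. We then record its position, with precision proportional to the flow speed, each time it crosses one of finitely many spheres. Slow orbits cross these spheres rarely, so this costs little entropy. Countable partitions subordinate to a variable scale go back to Ma\~n\'e~\cite{Mane}, and were used for singular flows in~\cite{SYY}.

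\begin{lemma}\label{l.partition}
There are $c,\varepsilon_0>0$, independent of $Y\in\cU$ and of $\mu$, such that for $\varepsilon\le\varepsilon_0$ there is a controlling partition $\cQ$ with $H_\mu(\cQ)\le c\,\varepsilon|\log\varepsilon|$.
\end{lemma}

\begin{proof}
Fix a finite $\delta/8$-dense set $Z\subset M$. For $\rho\in[\delta/4,\delta/2]$, let
$$
S_\rho=\{x:\ |d(x,z)-\rho|\le\kappa|Y(x)|\mbox{ for some }z\in Z\}.
$$
If $x\notin S_\rho$, the segment $\phi_{[-m,m]}(x)$ meets none of the spheres of radius $\rho$ centered on $Z$. Let $j_0$ be the largest integer with $2^{1-j_0}\ge2\varepsilon/\beta$. For small $\varepsilon$ we have $j_0\ge1$. For $j\ge j_0$, put
$$
R_j(\rho)=\{x\in S_\rho:\ 2^{-j}\le|Y(x)|<2^{1-j}\}.
$$

For each $x$, the set of $\rho$ such that $x\in R_j(\rho)$ has length $O(2^{-j})$. By Fubini's theorem, $\int\mu(R_j(\rho))\,d\rho=O(2^{-j})$. So we can choose $\rho$ for which the numbers $p_j=\mu(R_j(\rho))$ satisfy
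\begin{equation}\label{e.mass}
\sum_{j\ge j_0}j\,p_j=O(j_02^{-j_0}).
\end{equation}
Cut each $R_j(\rho)$ into $O(2^{jd})$ Borel sets of diameter at most $\beta2^{-j}$. Let $\cQ$ consist of all these sets, together with the complement of their union.

The last element has measure $1-\sum p_j$, so it contributes at most $\sum p_j$ to the entropy. For the others we use the inequality $-p\log p\le jp+e^{-j}$. With~\eqref{e.mass}, we obtain
$$
H_\mu(\cQ)\le\sum_{j\ge j_0}\big(p_j-p_j\log p_j+O(j)\,p_j\big)=O(j_02^{-j_0})=O(\varepsilon|\log\varepsilon|).
$$

It remains to check that $\cQ$ is controlling. Let $x$ be regular, and let $y\in B_\infty(x,2\varepsilon)$ have the same itinerary. If $g^kx\in S_\rho$, then $k$ is a close time. Indeed, either $|Y(g^kx)|\ge2\varepsilon/\beta$, or $g^kx$ belongs to some $R_j(\rho)$ and
$$
d(g^kx,g^ky)\le\beta2^{-j}\le\beta|Y(g^kx)|.
$$
Now let $k<k'$ be consecutive close times with $k'>k+1$. The intermediate iterates of $x$ lie outside $S_\rho$, so $\phi_{[km,k'm]}(x)$ meets none of the spheres. It starts within $\delta/8$ of some $z\in Z$, and therefore stays in $B(z,\rho)$. Since $\rho+2\varepsilon<\delta$, both segments lie in $B(z,\delta)$.
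\end{proof}

\subsection{Proof of Theorem~\ref{m.A}}

By Proposition~\ref{p.zero} and Lemma~\ref{l.partition}, every ergodic measure $\nu$ on $\Omega$ satisfies $h_\nu(G|\cA)\le c\,\varepsilon|\log\varepsilon|$. Together with~\eqref{e.tail}, this proves the first item. If $\Sing(X)$ is totally disconnected, we use Lemma~\ref{l.trivial} instead and get $h_\nu(G|\cA)=0$ for every $\nu$. This proves the second item.\qed

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary~\ref{mc.B}]
Let $L$ be a common Lipschitz constant for the maps $\phi_t$ with $|t|\le1$ and $Y\in\cU$. Bowen's inequality~\cite{B72} states that
$$
h_\mu(Y)\le h_\mu(\phi_1,\xi)+h^*(Y,\varepsilon)
$$
for every invariant measure of $Y$ and every finite partition $\xi$ with diameter less than $\varepsilon/L$.

Choose such a partition whose boundary is null for the limit measure $\mu$. Denote by $f_n$ and $f$ the time-one maps of $X_n$ and $X$. For every $k\ge1$, Theorem~\ref{m.A} gives
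\begin{align*}
\limsup_nh_{\mu_n}(X_n)&\le\limsup_n\frac1kH_{\mu_n}\Big(\bigvee_{j=0}^{k-1}f_n^{-j}\xi\Big)+c\,\varepsilon|\log\varepsilon|\\
&=\frac1kH_\mu\Big(\bigvee_{j=0}^{k-1}f^{-j}\xi\Big)+c\,\varepsilon|\log\varepsilon|.
\end{align*}
Letting $k\to\infty$ and then $\varepsilon\to0$ proves (1). Items (2) and (3) follow from (1), the variational principle and the compactness of the space of probability measures. Item (4) holds because every asymptotically entropy expansive homeomorphism has a principal symbolic extension~\cite{BFF}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{mc.C}]
The star condition is open, and a homoclinic tangency can be perturbed to produce a non-hyperbolic periodic orbit. So star vector fields are away from tangencies. In both cases, upper semi-continuity is therefore given by Corollary~\ref{mc.B}.

Lower semi-continuity comes from the work of Li, Shi, Wang and Wang~\cite{LSWW}. They consider a hyperbolic ergodic measure of a $C^1$ vector field, with positive entropy, whose stable and unstable bundles are dominated for the linear Poincar\'e flow. They show that its entropy is approximated by that of non-singular hyperbolic horseshoes, and deduce that the topological entropy is lower semi-continuous at every star vector field.

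Now let $\dim M=3$. By Ruelle's inequality, an ergodic measure with positive entropy has one positive and one negative exponent on the normal bundle. By Proposition~\ref{p.dom}, the corresponding splitting is dominated. So $h_{top}(X)$, if positive, is approximated by the entropies of horseshoes. These horseshoes persist under perturbation and their entropies vary continuously, which gives lower semi-continuity at $X$.
\end{proof}

\end{document}
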